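# Hölder continuity of the gradient for the elliptic and parabolic $(1,p)$-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatial gradient of a weak solution of $\partial_tu-\Delta_1u-\Delta_pu=0$ is locally Hölder continuous, also across the facet $\{\nabla u=0\}$, for all $n\ge2$ and $1<p<\infty$. Previously only continuity was known, even for stationary solutions. For $p\le 2n/(n+2)$ we need only the critical integrability $u\in L^{n(2-p)/p}_{\rm loc}$. We also treat elliptic anisotropies and forces in $L^r_tL^q_x$ with $n/q+2/r<1$.

## 1. Introduction

Let $n\ge2$ and $1<p<\infty$. We study the scalar equation
$$\partial_tu-\operatorname{div}\nabla E(\nabla u)=f,\qquad E=E_1+E_p. \tag{1.1}$$
The model density $E(\xi)=|\xi|+|\xi|^p/p$ gives the $(1,p)$-Laplace equation. For $p=2$ it describes Bingham flow in a pipe.

A *weak solution* is a function $u\in C_t(L^2_{\rm loc})\cap L^p_{\rm loc}(W^{1,p}_{\rm loc})$ such that $\partial_tu-\operatorname{div}\sigma=f$ in distributions, for some measurable $\sigma\in\partial E(\nabla u)$. Put
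$$p_c=\frac{2n}{n+2},\qquad s_c=\frac{n(2-p)}p .$$

### Known results

Stationary solutions are $C^1$. This is due to Fuchs and Seregin [FS] for $n=p=2$, to Giga and Tsubouchi [GT] for convex solutions, and to Tsubouchi [T2] in general.

For the parabolic equation, Tsubouchi proved that $\nabla u$ is continuous when $p>p_c$ [T3]. The main theorem of [T4] gives the same conclusion when $p\le p_c$, $f=0$ and $u\in L^s_{\rm loc}$ with $s>s_c$. The strongest result we know for the model is [T5]. It gives continuity of the gradient, also for systems, when $f\in L^r_tL^q_x$ and $n/q+2/r<1$, again with $s>s_c$ if $p\le p_c$.

These results are qualitative across the facet, where the ellipticity ratio blows up like $|\nabla u|^{1-p}$. Hölder continuity of the gradient is posed as an open problem in [T1, §1.2]. In [T5, §1.2] it is described as open even for stationary problems.

### New results

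We say that $E$ satisfies **(A)** if $E_1,E_p$ are convex on $\mathbb R^n$ and smooth away from $0$, $E_1$ is positively one-homogeneous, and there are $0<\lambda\le\Lambda$ such that, for $\xi\neq0$,
$$E_1(\xi)\ge\lambda|\xi|,\qquad D^2E_1(\xi)[z,z]\ge\lambda\frac{|z|^2}{|\xi|}\ \ (z\perp\xi),\qquad D^2E_p(\xi)\ge\lambda|\xi|^{p-2}I,$$
$$|D^kE_1(\xi)|\le\Lambda|\xi|^{1-k},\qquad |D^kE_p(\xi)|\le\Lambda|\xi|^{p-k}\qquad(0\le k\le3).$$
The model density satisfies (A).

**Theorem 1.1.** Assume (A). There is $\alpha=\alpha(n,E)\in(0,1)$ such that every stationary solution in $B_1$ with $f=0$ and $|\nabla u|\le M$ satisfies
$$[\nabla u]_{C^{\alpha}(B_{1/2})}\le C(n,E,M).$$

**Theorem 1.2.** Assume (A), and let $n/q+2/r<1$. There is $\beta=\beta(n,E,q,r)>0$ with the following property. If $u$ is a weak solution in $B_2\times(-2,0)$ with $|\nabla u|\le M$ and $\|f\|_{L^r_tL^q_x}\le M$, then
$$|\nabla u(x,t)-\nabla u(y,s)|\le C\big(|x-y|+|t-s|^{1/2}\big)^\beta$$
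in $B_{1/2}\times(-1,0)$, where $C=C(n,E,q,r,M)$.

**Theorem 1.3.** Let $1<p\le p_c$ and $f=0$. Suppose that $E$ is convex and that every $\sigma\in\partial E(\xi)$ satisfies $\sigma\cdot\xi\ge c|\xi|^p$ and $|\sigma|\le C(1+|\xi|^{p-1})$. Then every weak solution in $L^{s_c}_{\rm loc}$ is locally bounded. Hence the main theorem of [T4] holds at the endpoint $s=s_c$, for all the densities considered there.

**Corollary 1.4.** The spatial gradient is locally Hölder continuous in each of the following cases.

1. $E$ satisfies (A), $f=0$, and $u$ is any weak solution, assumed to lie in $L^{s_c}_{\rm loc}$ if $p\le p_c$.
2. $E$ is the model density and $u$ is a scalar weak solution in the sense of [T5], with $f\in L^r_tL^q_x$ and $n/q+2/r<1$. If $p\le p_c$, assume $u\in L^s_{\rm loc}$ for some $s>s_c$.
3. $u\in W^{1,p}_{\rm loc}$ solves $-\Delta_1u-\Delta_pu=f\in L^q$ with $q>n$.

*Proof.* The gradient is locally bounded. This follows from [T3], [T4] and Theorem 1.3 in case 1, from [T5] in case 2, and from [T1] in case 3. Apply Theorem 1.2 to $R^{-1}u(x_0+Rx,t_0+R^2t)$. ∎

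Case 1 strengthens the conclusion of [T4] and weakens its integrability hypothesis. Our exponents are not explicit. For $p>2$ they cannot exceed $1/(p-1)$, because $nt+(|x|-1)_+^{p'}/p'$ solves the model equation (compare [T5]). Condition (A) requires more smoothness than [T4], as well as ellipticity of $E_1$. For the remaining densities of [T4] we prove only Theorem 1.3.

### Method

Where the gradient is small, the level sets of a stationary solution almost minimize an anisotropic perimeter. We show that either the supremum of $|\nabla u|$ drops by a fixed factor in a smaller ball, or $u$ is monotone there in a cone of directions (§5). In the second case we iterate on thin ellipsoids, whose aspect ratio compensates for the loss of ellipticity (§6). Section 7 reduces the parabolic problem to the stationary one.

Several ideas are borrowed: minimality of level sets [BDG], doubling of variables [IL], the passage from approximate to full monotonicity [C], cut-off functions on the graph [K], and Bernstein's technique. Corollary 3.2 and Lemma 3.3 are versions of arguments of Savin [S] and Colombo–Figalli [CF].

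Theorem 1.3 is a short De Giorgi iteration. For the $p$-Laplacian, qualitative boundedness at $p=p_c$ is known; see the discussion in [BDGL, §1].

## 2. Level sets

In §§2–6 we assume (A), and *solution* means stationary solution with $f=0$. Equivalently, a solution is a local minimizer of $\int E(\nabla u)$. This class is invariant under $u\mapsto\rho^{-1}u(x_0+\rho\,\cdot)$.

We write $x=(x',x_n)$. Constants depend only on $n$ and $E$ unless stated otherwise. Rotating coordinates preserves (A) with the same $\lambda,\Lambda$.

Solutions satisfy the Lipschitz estimate
$$\sup_{B_{R/2}}|\nabla u|^p\le CR^{-n}\int_{B_R}(1+|\nabla u|^p) \tag{2.1}$$
(see [FFM], or [T1] for the model). They are $C^1$ [T2], and therefore smooth in $\{\nabla u\ne0\}$.

Sets are identified up to null sets. Let $\operatorname{spt}F$ be the support of $\chi_F\,dx$, and let $\partial F=\operatorname{spt}F\cap\operatorname{spt}F^c$. A set $F$ of locally finite perimeter is an *$\varepsilon$-minimizer* in $D$ if
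$$\int_UE_1(D\chi_F)\le(1+\varepsilon)\int_UE_1(D\chi_G)\qquad\text{whenever }F\triangle G\Subset U\Subset D,\ U\text{ open}.$$
An *entire minimizer* is a $0$-minimizer in $\mathbb R^n$. We use the following classical facts [SSA, DM].

**(G1)** If $F_k$ are $\varepsilon_k$-minimizers in $B_{R_k}$, with $\varepsilon_k\to0$ and $R_k\to\infty$, then a subsequence converges in $L^1_{\rm loc}$ to an entire minimizer $F$. By the uniform density estimates, limits of points of $\operatorname{spt}F_k$ lie in $\operatorname{spt}F$. The same holds for the complements.

**(G2)** The boundary of a minimizer is a smooth hypersurface outside a closed $\mathcal H^{n-2}$-null set.

**(G3)** There is $\eta_*>0$ such that, if a minimizer in $B_R$ satisfies
$$\{x\cdot e>\eta_*R\}\cap B_R\subset F\cap B_R\subset\{x\cdot e>-\eta_*R\} \tag{2.2}$$
for a unit vector $e$, then $\partial F\cap B_{R/2}$ is a smooth graph with curvature at most $C/R$.

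**Lemma 2.1.** Let $u$ be a solution with $|\nabla u|\le\mu$, where $\Lambda\mu^{p-1}\le\lambda/2$. Put $\Psi(x,\xi)=E_1(\xi)+\nabla E_p(\nabla u(x))\cdot\xi$. Then every $F=\{u>s\}$ minimizes $\int\Psi(x,D\chi_F)$ under compact perturbations. In particular, $F$ is a $C\mu^{p-1}$-minimizer.

*Proof.* The integrand $\Psi$ is continuous, convex and one-homogeneous in $\xi$, and comparable to $|\xi|$. The flux satisfies $\sigma\cdot\xi\le\Psi(x,\xi)$, with equality when $\xi$ is a nonnegative multiple of $\nabla u(x)$.

Let $u_j=\min\{1,j(u-s)_+\}$. Test $\operatorname{div}\sigma=0$ with $\zeta(u_j-w)$, where $\zeta\geq0$ is a cut-off function and $w$ is smooth. This gives
$$\int\zeta\,\Psi(x,\nabla u_j)\le\int\zeta\,\Psi(x,Dw)+C\int|\nabla\zeta|\,|u_j-w| .$$
By mollification the inequality holds for $w\in BV_{\rm loc}$. The choice $w=0$ shows that $F$ has locally finite perimeter. Now take $w=\chi_G$ and $\zeta=1$ near $F\triangle G$, let $j\to\infty$, and use lower semicontinuity. ∎

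**Lemma 2.2.** An entire minimizer $F$ with $\partial F\neq\emptyset$ is a half-space in each of these cases:

(a) (2.2) holds for arbitrarily large $R$, with $e$ depending on $R$;

(b) $\partial F$ contains a hyperplane;

(c) $F$ or $F^c$ is contained in a half-space.

*Proof.* Case (a) follows from (G3). Let $\Pi=\{x_n=0\}$ and $H^\pm=\{\pm x_n>0\}$. Note that the complement of a minimizer is a minimizer for $E_1(-\,\cdot)$.

*Step 1: if $F\subset H^+$, then $\operatorname{spt}F$ either contains $\Pi$ or misses $\Pi$.* Suppose it does not contain $\Pi$. After a horizontal translation, $F\cap B_{2\rho}=\emptyset$. Given $R>\rho$, put
$$\psi(x')=t\big(e^{-N|x'|^2}-e^{-NR^2}\big),\qquad Y=\nabla E_1(-\nabla\psi,1).$$
For $N$ large and then $0<t<\rho$ small, $\operatorname{div}Y<0$ on $\{\rho\le|x'|\le R\}$. This region contains the bounded set $W=F\cap\{x_n<\psi\}$.

The integrand $E_1(\xi)-Y\cdot\xi$ is nonnegative and vanishes on the upward normal to the graph of $\psi$. Hence replacing $F$ by $F\setminus W$ changes the $E_1$-perimeter by at most $\int_W\operatorname{div}Y$. Minimality forces $|W|=0$. Since $R$ is arbitrary, $\operatorname{spt}F$ misses $\Pi$.

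*Step 2: if $\Pi\subset\partial F$, then $F$ coincides with $H^+$ or $H^-$ near $\Pi$.* Near a regular point lying in $\Pi$, the boundary $\partial F$ coincides with $\Pi$. By (G2), these points form a connected subset of $\Pi$ of full measure. So $F$ lies on the same side at all of them, say in $H^+$.

Put $G_1=F\cap H^-$ and $G_2=H^+\setminus F$. Then
$$\chi_F=\chi_{H^+}+\chi_{G_1}+\chi_{G_2^c}-1,$$
and the three derivatives on the right are mutually singular. By the coarea formula, $\chi_F$ minimizes $\int E_1(Dw)$ under compact perturbations in $BV$. Subadditivity of $E_1$ then shows that each summand is minimizing. Neither $\operatorname{spt}G_1$ nor $\operatorname{spt}G_2$ contains $\Pi$, so both miss $\Pi$ by Step 1.

*Step 3.* In cases (b) and (c), take a blow-down $F_\infty=\lim F/R_j$ with $R_j\to\infty$. By (G1) and Step 1, $\partial F_\infty$ contains a hyperplane through $0$. By Step 2, $F_\infty$ is a half-space in some ball $B_{2c}$. By (G1), $F$ satisfies (2.2) with $R=cR_j$ for large $j$. Apply (a). ∎

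We call $u$ **$\eta$-flat** in a ball $B$ of radius $\rho$, in the unit direction $e$, if
$$x,y\in B,\quad u(x)>u(y)\quad\Longrightarrow\quad(y-x)\cdot e\le\eta\rho .$$

**Lemma 2.3.** Let $u_k$ be solutions in $B_{R_k}$, with $R_k\to\infty$ and $\sup|\nabla u_k|\to0$. Suppose that $\{u_k>s_k\}\to\{x\cdot e>c\}$ in $L^1_{\rm loc}$. Then, for any $\eta,R>0$, $u_k$ is $\eta$-flat in $B_R$ in the direction $e$ for large $k$.

*Proof.* Otherwise, along a subsequence, there are $x_k\to x$, $y_k\to y$ and $t_k$ with $u_k(x_k)>t_k>u_k(y_k)$ and $(y-x)\cdot e\ge\eta R$. By Lemma 2.1 and (G1), we may assume that $\{u_k>t_k\}$ converges to an entire minimizer $G$, with $x\in\operatorname{spt}G$ and $y\in\operatorname{spt}G^c$.

Level sets are nested, so $G$ contains or is contained in $\{z\cdot e>c\}$. By Lemma 2.2(c), $G=\{z\cdot e>c'\}$. Thus $x\cdot e\ge c'\ge y\cdot e$, a contradiction. ∎

## 3. A two-point estimate

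Let $d\ge 2$ and $K\geq1$. A Lipschitz function $U\in C^1(B_1)$, with $B_1\subset\mathbb R^d$, has property $(H_K)$ if the following holds. On the set $O=\{|\nabla'U|<K^{-1}\partial_dU\}$ the function $U$ is $C^2$, and there are vector fields $X_1,\dots,X_d$ with $|X_k|\le K$ such that:

- **(H1)** $\sum_kD^2U[X_k,X_k]=0$.
- **(H2)** $X_k\cdot\nabla U=0$ for $k<d$, and the square matrix $(X_1',\dots,X_{d-1}')$ has an inverse of norm at most $K$.
- **(H3)** If $x,y\in O$ and $\Delta:=|\nabla U(x)-\nabla U(y)|/|\nabla U(y)|\le\frac12$, then $|X_k(x)-X_k(y)|\le K\Delta$ for all $k$, and
$$(X_d\cdot\nabla U)(x)=c\,(X_d\cdot\nabla U)(y)\quad\text{for some $c$ with }|c-1|\le K\Delta.$$

No ellipticity is required in the direction transverse to the level sets.

**Lemma 3.1.** There are $C_1,\eta_0>0$, depending only on $d$ and $K$, with the following property. Let $U$ satisfy $(H_K)$, and let $0<\eta\le\eta_0$ and $t\ge0$. Suppose that all $x,y\in B_1$ with $U(x)>U(y)$ satisfy

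(i) $y_d-x_d\le\eta$;

(ii) $y_d-x_d\le K|x'-y'|+t$, provided $x\in B_{3/4}$.

Then all such pairs with $x\in B_{1/2}$ satisfy
$$y_d-x_d\le C_1\eta|x'-y'|+2t.$$
In particular, if $t=0$, then $|\nabla'U|\le C_1\eta\,\partial_dU$ in $B_{1/2}$.

*Proof.* Fix $x_0\in B_{1/2}$. Put $L=C_1\eta$ with $C_1\ge16$, and define
$$\omega(r)=r-\tfrac14r^2,\qquad\psi(x)=32\eta|x-x_0|^2,$$
$$g(x,y)=y_d-x_d-L\omega(|x'-y'|)-\psi(x)-2t .$$
It suffices to show that no pair has both $g\ge0$ and $U(x)>U(y)$.

Suppose one does. For small $\gamma>0$, the maximum of $U(x)-U(y)+\gamma g$ over $\{g\ge0\}\subset\overline B_1\times\overline B_1$ is attained at a pair with $U(x)>U(y)$. Let $r=|x'-y'|$ at this pair.

*Location of the maximum.* By (i), $\psi(x)+Lr/2\le y_d-x_d\le\eta$. For $\eta\le1/8$ this gives $x\in B_{3/4}$, $r\le1/8$ and $y\in B_1$. By (ii),
$$\psi(x)+2t\le y_d-x_d\le Kr+t.$$
Hence $\psi(x)+t\le Kr$ and $0\le y_d-x_d\le2Kr$. Since $x\ne y$, we have $r>0$. Moreover,
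$$|\nabla\psi(x)|^2=128\eta\,\psi(x)\le128\eta\min\{\eta,Kr\}. \tag{3.1}$$

*Optimality conditions.* Let $\nu=(y'-x')/r$ and $N=(-L\omega'(r)\nu,1)$. There is a multiplier $m\ge\gamma>0$ such that
$$\nabla U(x)=m(N+\nabla\psi(x)),\qquad\nabla U(y)=mN.$$
If $\eta_0$ is small in terms of $C_1$ and $K$, then $x,y\in O$ and $\Delta\le|\nabla\psi(x)|\le\frac12$.

A pair $(X,Y)$ is tangent to the level set of $g$ exactly when $\nabla U(x)\cdot X=\nabla U(y)\cdot Y$. For such pairs, the second-order condition reads
$$D^2U(x)[X,X]-D^2U(y)[Y,Y]\le m\big(L\,\mathsf H(Y'-X')+64\eta|X|^2\big), \tag{3.2}$$
where
$$\mathsf H(z)=-\tfrac12(z\cdot\nu)^2+\frac{\omega'(r)}r\big(|z|^2-(z\cdot\nu)^2\big).$$

*Choice of directions.* Recombine $X_1,\dots,X_{d-1}$ by one orthogonal matrix, the same at $x$ and $y$, so that $X_1'(x)=b\nu$ with $b\ge1/K$. This is possible by (H2). It preserves (H1), and changes the other bounds only by dimensional factors.

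By (H2) and (H3), the pairs
$$(X_1(x),-cX_1(y)),\qquad(X_k(x),cX_k(y))\quad(2\le k\le d)$$
are tangent. For the first pair, $Y'-X'=-2b\nu+O(\Delta)$. For the others, $Y'-X'=O(\Delta)$.

Sum (3.2) over these pairs. The left side vanishes by (H1). By (3.1), $\Delta\le C\eta$ and $\Delta^2/r\le C\eta$. Therefore
$$0\le C_1\eta\Big(-\frac1{2K^2}+C\eta\Big)+C\eta,\qquad C=C(d,K).$$
This is false if we choose $C_1$ large and then $\eta_0$ small. ∎

**Corollary 3.2.** Let $a$ be a symmetric $K$-Lipschitz matrix field on $B_{1/K}$ with $K^{-1}I\le a\le KI$. Let $w\in C^1(B_1)$ satisfy $|\nabla w|\le K$. Suppose that, on $\{|\nabla w|<1/K\}$, $w$ is $C^2$ and $\operatorname{tr}(a(\nabla w)D^2w)=0$. If $\operatorname{osc}w$ is small in terms of $n$ and $K$, then $|\nabla w|\le C(n,K)\operatorname{osc}w$ in $B_{1/2}$.

*Proof.* Apply Lemma 3.1 with $t=0$ to $U(x,z)=z-w(x)$ in dimension $n+1$. Take $X_{n+1}=0$, $c=1$ and $X_k=(a_k,a_k\cdot\nabla w)$, where $a_1,\dots,a_n$ are the columns of $\sqrt{a(\nabla w)}$. ∎

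**Lemma 3.3.** Let $v\in C^1(B_1)$ with $|\nabla v|\le M$, let $m_0>0$, and let $\tilde E$ be a function on $\mathbb R^n$. Suppose that, for every $\xi_0\in\nabla v(B_1)$ with $|\xi_0|\ge m_0/2$:

- $\tilde E$ is smooth on $B_{1/K}(\xi_0)$, with $K^{-1}I\le D^2\tilde E\le KI$ and $|D^3\tilde E|\le K$ there;
- $v$ is a smooth solution of $\operatorname{div}\nabla\tilde E(\nabla v)=0$ on $\{|\nabla v-\xi_0|<1/K\}$.

Then there are $\theta,C>0$, depending only on $n,K,M,m_0$, such that either $|\nabla v|\le m_0$ in $B_\theta$, or
$$|\nabla v(x)-\nabla v(0)|\le C|x|\quad\text{in }B_1. \tag{3.3}$$

*Proof.* We may assume $m:=\sup|\nabla v|>m_0$. Suppose that $\xi_0=\nabla v(P)$ satisfies $|\xi_0|>(1-\delta)m$ for some $P\in B_{1/4}$. Put $e=\xi_0/|\xi_0|$ and
$$g=\min\{m-\partial_ev,\ m/2\}.$$
Then $g$ is a nonnegative weak supersolution of a uniformly elliptic equation in divergence form. The coefficients are $D^2\tilde E(\nabla v)$ on $\{\partial_ev\ge m/2\}$ and $I$ elsewhere. The weak Harnack inequality gives $\int_{B_{1/2}}g\le C\delta$.

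Now $|\nabla v-me|^2\le2m(m-\partial_ev)\le8mg$. By Morrey's inequality and the gradient bound,
$$\operatorname{osc}_{B_{1/2}}(v-\xi_0\cdot x)\le C\delta^{1/(n+1)}.$$
For a fixed small $\delta$, Corollary 3.2 gives $|\nabla v-\xi_0|<1/(2K)$ in $B_{1/4}$. The De Giorgi–Nash and Schauder estimates then give $|D^2v|\le C$ in $B_{1/8}$, which implies (3.3).

If there is no such $P$, then $|\nabla v|\le(1-\delta)m$ in $B_{1/4}$. Rescale and repeat. After a bounded number of steps, one of the two conclusions holds. ∎

## 4. Anisotropic rescaling

Let $u$ be a solution. Let $r,\mu>0$, $0<h\le1$, and $\ell\in\mathbb R^{n-1}$ with $|\ell|\le4$. Define
$$Tx=(x',\ \ell\cdot x'+hx_n),\qquad S\xi=(h\xi'-\xi_n\ell,\ \xi_n),\qquad\epsilon=\frac{\mu^{p-1}}{h^2}.$$
The *normalization of $u$ with parameters $(r,h,\ell,\mu)$* is
$$v(x)=\frac{u(rTx)}{\mu hr}.$$
It satisfies $\nabla u(rTx)=\mu S\nabla v(x)$. Hence $v$ is a solution for the density $\tilde E(\xi)=E(\mu S\xi)/(\mu h^2)$. We have $D^2\tilde E=A_1+\epsilon A_p$, where
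$$A_1=h^{-2}S^{\top}D^2E_1(S\xi)S,\qquad A_p=\mu^{2-p}S^{\top}D^2E_p(\mu S\xi)S .$$

Consider the convex set $\Gamma=\{|\xi'|\le2\xi_n,\ 0<\xi_n\le2\}$. On it, $\xi_n\le|S\xi|\le7\xi_n$. Define the $n\times(n-1)$ matrix $J(\xi)$ by $J^\top z=z'-z_n\xi'/\xi_n$. A symmetric matrix that annihilates $\xi$ equals $JaJ^\top$, where $a$ is its upper left $(n-1)\times(n-1)$ block.

By homogeneity, $A_1\xi=0$. The block of $A_1$ is $a_1=(\partial_{ij}E_1(S\xi))_{i,j<n}$, in which the factor $h^{-2}$ has cancelled. So (A) gives, on $\Gamma$ and for $k=0,1$,
$$\begin{gathered}A_1=Ja_1J^\top,\qquad a_1\ge c\,\xi_n^{-1}I,\qquad|D^ka_1|\le C\xi_n^{-1-k},\\ A_p[z,z]\ge c\,\xi_n^{p-2}z_n^2,\qquad|D^kA_p|\le C\xi_n^{p-2-k}.\end{gathered} \tag{4.1}$$
The constants do not depend on $r,h,\ell,\mu$.

**Lemma 4.1.** There is $K_0=K_0(n,p,\lambda,\Lambda)\ge3$ such that a Lipschitz normalization $v$ has property $(H_{K_0})$ whenever $\epsilon\le1$ and $\partial_nv\le1$ in $B_1$.

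*Proof.* On $\Gamma$ define
$$X_n(\xi)=\sqrt{\epsilon\xi_n}\,\frac{A_p\xi}{\sqrt{A_p[\xi,\xi]}} .$$
The matrix $\xi_nD^2\tilde E-X_n\otimes X_n$ annihilates $\xi$. By the Cauchy–Schwarz inequality it is at least $\xi_nA_1$. Using (4.1) and $p>1$, we see that it equals $JaJ^\top$ with $cI\le a\le CI$ and $|Da|\le C/\xi_n$.

Let $X_1,\dots,X_{n-1}$ be the columns of $J\sqrt a$. Then $\sum_kX_k\otimes X_k=\xi_nD^2\tilde E$, and
$$|X_k|\le C,\qquad|DX_k|+|D\log(\xi\cdot X_n)|\le C/|\xi|.$$
Evaluating at $\xi=\nabla v$ gives (H1) and (H2). Integrating along the segment between two gradients gives (H3). ∎

## 5. Gradient decay or monotonicity

**Lemma 5.1.** For every $\eta\in(0,\frac14)$ there is $\delta(\eta)>0$ with the following property. Let $u$ be a solution in $B_1$ with $|\nabla u|\le\mu$, where $0<\mu\le\delta$. Suppose that $\partial_eu(0)\ge(1-\delta)\mu$ for a unit vector $e$. Then $u-u(0)$ takes both signs in $B_\eta(y)$, for every $y\perp e$ with $|y|\le\frac14$.

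*Proof.* Take $e=e_n$, $v=(u-u(0))/\mu$ and $\epsilon=\mu^{p-1}$. We use §4 with $h=1$ and $\ell=0$. Put $\xi=\nabla v$, $A=A_1(\xi)+\epsilon A_p(\xi)$, and
$$\mathcal L=\operatorname{div}(A\nabla\,\cdot),\qquad Q=\sum_kA[\nabla\partial_kv,\nabla\partial_kv].$$

*Differential inequalities.* We work where $|\xi|\ge\frac12$. If $P$ denotes the projection onto $\xi^\perp$, then
$$Q\ge c\big(|PD^2v|^2+\epsilon|D^2v|^2\big).$$
Homogeneity gives $A_1\xi=0$ and $D^3E_1(\xi)[\xi,\xi,\cdot]=0$. Therefore
$$|\mathcal Lx_j|\le C\big(|PD^2v|+\epsilon|D^2v|\big)\le C\sqrt Q,\qquad|\mathcal Lv|\le C\epsilon|D^2v|\le C\sqrt{\epsilon Q}. \tag{5.1}$$
Let $G=2-\xi_n-|\xi|^2$. Since $\mathcal L\partial_kv=0$, we have $\mathcal LG=-2Q$. Also $G(0)\le3\delta$, and $G\ge\frac12|\xi-e_n|^2$ throughout $B_1$.

*The barrier.* Suppose that $v\ge0$ in $B_\eta(y)$. Define
$$Z(x)=\Big(x'-y',\ \frac{v(x)}{\sqrt\epsilon}+\eta\Big),\qquad\mathcal B=e^{-N|Z|^2}-e^{-N/4}-\frac{4x_n^2}{\eta^2}.$$
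Then $\mathcal B(0)\ge e^{-N/8}-e^{-N/4}>0$.

Where $\mathcal B>0$, we have $|Z|<\frac12$ and $|x_n|<\eta/2$, so $|x|<\frac78$. We also have $|Z|\ge\eta/2$ there. Indeed, either $|x'-y'|\ge\eta/2$, or $x\in B_\eta(y)$ and then $Z_n\ge\eta$.

We will choose $N$, then $\kappa>0$, then $\delta$. If $\delta$ is small, $G-\kappa\mathcal B$ is negative at $0$, so it has a negative interior minimum. At the minimum point, $\mathcal B>0$ and $|\xi-e_n|^2\le2\kappa$. In particular,
$$A[e_n,e_n]\le C(\kappa+\epsilon).$$

At this point consider the matrix $(A[\nabla Z_i,\nabla Z_j])_{i,j}$. Its upper left block is comparable to $I$. Its last diagonal entry is $A_p[\xi,\xi]$, which is comparable to $1$. The other entries are $O(\sqrt\epsilon)$. So it lies between $cI$ and $CI$ for small $\epsilon$. With (5.1) we obtain
$$\mathcal{LB}\ge e^{-N|Z|^2}(cN^2\eta^2-CN)-C\eta^{-2}(\kappa+\epsilon)-C'\sqrt Q,\qquad C'=C'(N,\eta).$$

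Fix $N$ with $cN^2\eta^2-CN\ge1$. For small $\kappa$ and $\epsilon$ we get $\mathcal{LB}\ge\frac12e^{-N/4}-C'\sqrt Q$. Thus, at the minimum,
$$0\le\mathcal L(G-\kappa\mathcal B)\le-2Q+\kappa C'\sqrt Q-\tfrac\kappa2e^{-N/4}\le\tfrac18(\kappa C')^2-\tfrac\kappa2e^{-N/4}.$$
This is false for small $\kappa$. Since $\epsilon\le\delta^{p-1}$, all the smallness requirements can be met.

The case $v\le0$ in $B_\eta(y)$ is the same, with $Z_n=v/\sqrt\epsilon-\eta$. ∎

**Proposition 5.2.** There are $\mu_0,\delta_0,\theta_0\in(0,1)$, with $\Lambda\mu_0^{p-1}\le\lambda/2$, such that every solution in $B_1$ with $|\nabla u|\le\mu\le\mu_0$ satisfies one of the following:

- $|\nabla u|\le(1-\delta_0)\mu$ in $B_{\theta_0}$;
- after a rotation, $|\nabla'u|\le\partial_nu$ in $B_{\theta_0}$.

*Proof.* It suffices to show that $|\nabla u(0)|\ge(1-\delta_0)\mu$ implies the second conclusion in some fixed ball $B_{\theta/2}$. Indeed, take $\theta_0=\theta/8$. If the first conclusion fails at $P\in B_{\theta_0}$, apply this statement in $B_{1/2}(P)$.

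Let $C_1,\eta_0$ be given by Lemma 3.1 with $d=n$ and $K=K_0$. Fix $\eta\le\min\{\eta_0,\eta_*/3\}$ such that $(C_1+60)\eta\le\frac12$.

*Step 1: for suitable $\mu_0,\delta_0,\theta$, the function $u$ is $\eta$-flat in every ball $B\subset B_\theta$, in some direction $e_B$.*

Suppose this fails for $\theta=1/k$ and $\mu_0=\delta_0=\min\{1/k,\delta(k^{-2})\}$, for every large $k$. Dilating by $k$ gives solutions $u_k$ in $B_k$, with $|\nabla u_k|\le1/k$, that are not $\eta$-flat in some ball $B_{\rho_k}(x_k)\subset B_1$.

By Lemma 5.1, there is a hyperplane through $0$ such that $u_k-u_k(0)$ takes both signs in $B_{1/k}(y)$ for every $y$ in that hyperplane with $|y|\le k/4$. By Lemma 2.1 and (G1), a subsequence of $\{u_k>u_k(0)\}$ converges to an entire minimizer whose boundary contains a hyperplane. By Lemma 2.2(b), this minimizer is a half-space. By Lemma 2.3, $u_k$ is $o(1)$-flat in $B_2$.

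Choose $\rho_k\le1$ larger than half the supremum of the radii $\rho\leq1$ for which $u_k$ is not $\eta$-flat in $B_\rho(x_k)$, keeping $\rho_k$ such a radius. Then $\rho_k\to0$. The function
$$\tilde u_k=\rho_k^{-1}u_k(x_k+\rho_k\,\cdot)$$
is not $\eta$-flat in $B_1$, but it is $\eta$-flat in $B_R$ for $2\le R\le1/\rho_k$.

In particular $\tilde u_k$ is nonconstant in $B_1$. Choose $s_k$ strictly between two of its values there, and put $F_k=\{\tilde u_k>s_k\}$. For $1/\eta\le R\le1/\rho_k$, flatness gives a unit vector $e=e(k,R)$ with
$$\{x\cdot e>2\eta R\}\cap B_R\subset F_k\cap B_R\subset\{x\cdot e\ge-2\eta R\}.$$
By Lemma 2.2(a), a subsequence of $F_k$ converges to a half-space. Lemma 2.3 now shows that $\tilde u_k$ is $\eta$-flat in $B_1$ for large $k$. This is a contradiction.

*Step 2: flatness in all balls implies monotonicity.*

Let $t_*\in[0,\eta]$ be the least number with the following property: for every ball $B=B_\rho(a)\subset B_\theta$,
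$$x\in B_{\rho/2}(a),\ y\in B,\ u(x)>u(y)\quad\Longrightarrow\quad(y-x)\cdot e_B\le C_1\eta|y-x|+t_*\rho. \tag{5.2}$$
Fix such a ball $B$, and rescale and rotate so that $B=B_1$ and $e_B=e_n$. Let $x\in B_{3/4}$ and $y\in B_1$ satisfy $u(x)>u(y)$. We claim that
$$y_n-x_n\le\tfrac12|x-y|+\tfrac18t_*. \tag{5.3}$$

If $|x-y|\ge2\eta$, this follows from flatness. Otherwise, let $\hat e$ be the direction attached to $B_{1/8}(x)$. Then $|\hat e-e_n|\le60\eta$. If not, the point
$$z=x+\frac{e_n-\hat e}{10|e_n-\hat e|}$$
would satisfy $z_n-x_n>3\eta$ and $(y-z)\cdot\hat e>\eta$. Flatness in the two balls would give $u(x)\le u(z)\le u(y)$, which is false. Now (5.2) in $B_{1/8}(x)$ gives (5.3).

From (5.3) we get $y_n-x_n\le|x'-y'|+t_*/4$. By Lemma 4.1 with $h=1$ and $\ell=0$, we may apply Lemma 3.1 to $u/\mu$ with $t=t_*/4$. This yields (5.2) for $B$ with $t_*/2$ in place of $t_*$.

Since $B$ was arbitrary, $t_*=0$. As $C_1\eta\le\frac12$, (5.2) for $B=B_\theta$ gives $|\nabla'u|\le\partial_nu$ in $B_{\theta/2}$, after a rotation. ∎

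## 6. The monotone regime and the proof of Theorem 1.1

Let $u$ be a solution in $B_1$ with $|\nabla u|\le\mu_0$. Call $(r,h,\ell,\mu)$ **admissible** if $rTB_1\subset B_1$,
$$|\ell|+4h\le4,\qquad\mu^{p-1}\le h^2,$$
and the normalization $v$ satisfies
$$|\nabla'v|\le\partial_nv\le1\quad\text{in }B_1.$$
Decreasing $r$ preserves admissibility.

**Proposition 6.1.** There are $\theta_1\in(0,1)$ and $C$ such that, if $(r,h,\ell,\mu)$ is admissible, then one of the following holds:

1. $(\theta_1r,h/2,\tilde\ell,\mu)$ is admissible for some $\tilde\ell$;
2. $(\theta_1r,h,\ell,\mu/2)$ is admissible;
3. $|\nabla v(x)-\nabla v(0)|\le C|x|$ in $B_1$.

*Proof.* Let $\theta\le1/64$ be a small constant, fixed in Case A. Put $\epsilon_1=\theta^{2(n+1)}$.

**Case A: $\epsilon\le\epsilon_1$.** If $v$ is constant in $B_\theta$, alternative 2 holds. Otherwise, consider any $s$ strictly between $\inf_{B_\theta}v$ and $\sup_{B_\theta}v$. Let $D=\{|x'|<\frac14\}$.

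The function $v$ is nondecreasing in every direction $z$ with $z_n\ge|z'|$. Hence, in $D\times(-\frac34,\frac34)$,
$$\{v>s\}=\{x_n>\phi_s(x')\},\qquad|\nabla\phi_s|\le1,\quad|\phi_s(0)|\le2\theta,\quad|\phi_s|\le\tfrac12 .$$

*Comparison with a regular graph.* Change variables in Lemma 2.1. The set $\{v>s\}$ minimizes the functional with integrand $h^{-2}E_1(S\xi)+b(x)\cdot\xi$, where $b=h^{-2}S^\top\nabla E_p(\mu S\nabla v)$. Note that $|b|\le C\epsilon$.

Put $\Theta(z)=h^{-2}E_1(-hz-\ell,1)$ for $z\in\mathbb R^{n-1}$. Comparing epigraphs gives
$$\int_D\Theta(\nabla\phi_s)\le\int_D\Theta(\nabla\psi)+C\epsilon\int_D(1+|\nabla\psi|) \tag{6.1}$$
for all $\psi\in\phi_s+W_0^{1,2}(D)$ with $|\psi|\le\frac12$.

By (A), $0\le D^2\Theta\le CI$ everywhere, and $D^2\Theta\ge cI$ for $|z|\le2$. Thus $\bar\Theta(z)=\Theta(z)+(|z|-1)_+^2$ satisfies $cI\le D^2\bar\Theta\le CI$.

Let $\psi$ minimize $\int_D\bar\Theta(\nabla\psi)$ with boundary values $\phi_s$. Then $|\psi|\le\frac12$ and $\|\nabla\psi\|_{L^2}\le C$. By De Giorgi's theorem, $\psi$ is bounded in $C^{1,\gamma}(\{|x'|\le\frac3{16}\})$, for a fixed $\gamma\in(0,1)$.

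We have $\bar\Theta(\nabla\phi_s)=\Theta(\nabla\phi_s)$ and $\Theta\le\bar\Theta$. So (6.1) and uniform convexity give $\|\nabla(\phi_s-\psi)\|_{L^2}^2\le C\epsilon$. By Poincaré's inequality and the interior Lipschitz bounds,
$$|\phi_s-\psi|\le C\epsilon^{1/(n+1)}\le C\theta^2\qquad\text{for }|x'|\le\tfrac18.$$
With $\ell_s=\nabla\psi(0)$, it follows that
$$|\phi_s(x')-\phi_s(0)-\ell_s\cdot x'|\le C\big(|x'|^{1+\gamma}+\theta^2\big)\qquad\text{for }|x'|\le\tfrac18. \tag{6.2}$$

*A common slope.* The functions $\phi_s$ are ordered and $1$-Lipschitz, and $|\phi_s(0)|\le2\theta$. Evaluating (6.2) on $|x'|=\sqrt\theta$ therefore gives, for small $\theta$,
$$|\ell_s-\ell_{s'}|\le C\theta^{\gamma/2},\qquad|\ell_s|\le1+C\theta^{\gamma/2}\le2.$$
Let $\hat\ell$ be any one of the $\ell_s$. Suppose $x,y\in B_\theta$ and $v(x)>v(y)$. Applying (6.2) at a level between these two values yields
$$y_n-x_n-\hat\ell\cdot(y'-x')\le C\theta^{1+\gamma/2}. \tag{6.3}$$

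*Narrowing the cone.* Put $\tilde\ell=\ell+h\hat\ell$, so that $|\tilde\ell|+2h\le4$. The normalization with parameters $(\theta r/4,h,\tilde\ell,\mu)$ is
$$\hat v(x)=\tfrac4\theta\,v\big(\tfrac\theta4(x',\ x_n+\hat\ell\cdot x')\big).$$
It satisfies $|\nabla'\hat v|\le3\partial_n\hat v$ and $\partial_n\hat v\le1$. By (6.3), it is $C\theta^{\gamma/2}$-flat in $B_1$ in the direction $e_n$.

Apply Lemmas 4.1 and 3.1 with $t=0$. For a fixed small $\theta$ we obtain $|\nabla'\hat v|\le\frac12\partial_n\hat v$ in $B_{1/2}$. Since $\epsilon_1\le\frac14$, the parameters $(\theta r/8,h/2,\tilde\ell,\mu)$ are admissible.

**Case B: $\epsilon_1<\epsilon\le1$.** By (4.1), $D^2\tilde E$ is uniformly elliptic and Lipschitz on $\Gamma\cap\{\xi_n\ge\frac1{10}\}$, with fixed constants. This set contains $B_{1/20}(\xi_0)$ whenever $\xi_0\in\nabla v(B_1)$ and $|\xi_0|\ge\frac14$. Lemma 3.3 with $m_0=\frac12$ gives alternative 2 or 3. ∎

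**Proof of Theorem 1.1.** By translation and scaling, it suffices to prove
$$|\nabla u(x)-\nabla u(0)|\le C|x|^\alpha\quad\text{in }B_1.$$
Apply Lemma 3.3 with $\tilde E=E$ and $m_0=\mu_0$. Either we are done, or, after a dilation depending on $M$, we have $|\nabla u|\le\mu_0$ in $B_1$. From now on the constants do not depend on $M$.

Let $\theta=\min\{\theta_0,\theta_1\}$. Apply Proposition 5.2 repeatedly, as long as its first alternative holds. After $j$ steps,
$$|\nabla u|\le(1-\delta_0)^j\mu_0\quad\text{in }B_{\theta^j}.$$
If the second alternative occurs next, then $(\theta^{j+1},1,0,(1-\delta_0)^j\mu_0)$ is admissible after a rotation. From then on apply Proposition 6.1 repeatedly, stopping if alternative 3 occurs.

Each of alternatives 1 and 2 halves $h\mu$. For admissible parameters we have
$$\mu^{(p+1)/2}\le h\mu,\qquad B_{rh/5}\subset rTB_1,\qquad|\nabla u|\le7\mu\ \text{ on }rTB_1.$$

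Put $\kappa=\max\{1-\delta_0,2^{-2/(p+1)}\}$ and $\rho_k=\frac15(\theta/2)^{k+1}$. Define $\alpha\in(0,1)$ by $(\theta/2)^\alpha=\kappa$. After $k$ steps in total, the current value of $\mu$ is at most $C\kappa^k$. Here we use that $h\le1$ and $\mu^{p-1}\le h^2$, which give
$$\mu\le\big(2^{-(k-j)}(1-\delta_0)^j\big)^{2/(p+1)}\quad\text{in the second stage},$$
and we enlarge $\kappa$, if necessary, to $\max\{1-\delta_0,\frac12\}^{2/(p+1)}$, with $\alpha$ defined accordingly. Thus
$$|\nabla u|\le C\rho_k^\alpha\quad\text{in }B_{\rho_k}.$$

If the process never stops, this proves the claim. If it stops after $k$ steps, this proves the claim for $|x|\ge\rho_k$. For $|x|<\rho_k$, alternative 3 gives
$$|\nabla u(x)-\nabla u(0)|\le C\rho_k^\alpha\,\frac{|x|}{\rho_k}\le C|x|^\alpha .\qquad∎$$

## 7. The parabolic equation

Let $u$ be as in Theorem 1.2. Decreasing $q$ if necessary, we may assume $q<\infty$. Note that $q>n\ge2$. Define $\vartheta$ by
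$$1+\vartheta=2\Big(1-\frac1r\Big)\frac q{q+n}.$$
The condition $n/q+2/r<1$ says exactly that $\vartheta>0$. By continuity in $L^2_{\rm loc}$, every time slice of $u$ is $M$-Lipschitz.

The next lemma approximates a time slice, with an error much smaller than $\tau$, by a stationary solution whose force has size $1/\tau$.

**Lemma 7.1.** Let $t_0\in(-1,0)$ and $0<\tau\le1$. There are a function $V$ and a field $\sigma_V\in\partial E(\nabla V)$ such that, in $B_1$,
$$|\nabla V|\le C,\qquad|\operatorname{div}\sigma_V|\le C/\tau,$$
$$|V-u(\cdot,t_0)|\le C\tau^{1+\vartheta},\qquad|V-u(\cdot,t_0-\tau^2)|\le C\tau .$$

*Proof.* Shift time so that $t_0=\tau^2$. Extend $u(\cdot,0)$ from $B_2$ to a $C$-Lipschitz function $u_0$ on the torus $\mathbb R^n/8\mathbb Z^n$. Let $E^\kappa$ and $u_0^\kappa$ be mollifications at scale $\kappa$. Then $E^\kappa\ge0$ and $D^2E^\kappa>0$. Solve
$$\partial_tv=\operatorname{div}\sigma^\kappa,\qquad\sigma^\kappa=\nabla E^\kappa(\nabla v),\qquad v(\cdot,0)=u_0^\kappa$$
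on the torus. The maximum principle gives $|\nabla v|\le C$. For fixed $\kappa$ the equation is uniformly parabolic in this range of gradients, so a global smooth solution exists [LSU].

*A bound on the time derivative.* Let $A=D^2E^\kappa(\nabla v)$ and $\mathcal P=\partial_t-\operatorname{div}(A\nabla\,\cdot)$. Then $\mathcal P\partial_tv=0$ and $\mathcal P\partial_kv=0$. Hence
$$\mathcal P\big(E^\kappa(\nabla v)\big)=-\big|A^{1/2}D^2v\,A^{1/2}\big|^2\le-\frac1n\big(\operatorname{tr}(AD^2v)\big)^2=-\frac1n(\partial_tv)^2 .$$
It follows that $\mathcal P\big(t(\partial_tv)^2+nE^\kappa(\nabla v)\big)\le0$. By the maximum principle, uniformly in $\kappa$,
$$|\operatorname{div}\sigma^\kappa|=|\partial_tv|\le Ct^{-1/2}. \tag{7.1}$$

*Comparison with $u$.* Put $w=u-v$. Both fluxes $\sigma$ and $\sigma^\kappa$ are bounded by $C$. Since $|E-E^\kappa|\le C\kappa$ on bounded sets, adding the two subgradient inequalities gives
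$$(\sigma-\sigma^\kappa)\cdot\nabla w\ge-C\kappa.$$
Let $0\le\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and put $y(t)=\|\zeta w(\cdot,t)\|_{L^q}$. Testing the equation for $w$ with $\zeta^q|w|^{q-2}w$ gives
$$\frac d{dt}y^q\le C\kappa\,y^{q-2}+C\big(1+\|f(\cdot,t)\|_{L^q}\big)y^{q-1}.$$
So $Y=(y^q+\kappa^{q/2})^{1/q}$ satisfies $Y'\le C(1+\|f(\cdot,t)\|_{L^q})$ and $Y(0)\le C\sqrt\kappa$. Therefore
$$y(\tau^2)\le C\sqrt\kappa+C\tau^{2(1-1/r)}. \tag{7.2}$$

*Passage to the limit.* Along a sequence $\kappa\to0$, we have $v(\cdot,\tau^2)\to V$ uniformly and $\sigma^\kappa(\cdot,\tau^2)\to\sigma_V$ weakly-$*$ in $L^\infty$. By (7.1) and integration by parts, $\sigma^\kappa\cdot\nabla v\to\sigma_V\cdot\nabla V$ in distributions at time $\tau^2$. Pass to the limit in
$$E^\kappa(\xi)\ge E^\kappa(\nabla v)+\sigma^\kappa\cdot(\xi-\nabla v),$$
using lower semicontinuity. This shows that $\sigma_V\in\partial E(\nabla V)$ almost everywhere.

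The function $V-u(\cdot,\tau^2)$ is $C$-Lipschitz. Interpolating with (7.2) bounds it in $L^\infty(B_1)$ by $C\tau^{2(1-1/r)q/(q+n)}=C\tau^{1+\vartheta}$. The remaining bounds follow from (7.1). ∎

**Proof of Theorem 1.2.** Fix $t_0\in(-1,0)$, $x_0\in\overline B_{1/2}$ and $R\le\frac12$. Balls below are centered at $x_0$. Take $V$ from Lemma 7.1, and let $W$ minimize $\int_{B_R}E(\nabla W)$ with boundary values $V$. Let $\sigma_W$ be its divergence-free flux.

By minimality, $\int_{B_R}|\nabla W|^p\le CR^n$. By (2.1), $|\nabla W|\le C$ in $B_{R/2}$. Testing with $V-W$ and using Poincaré's inequality gives
$$\int_{B_R}(\sigma_V-\sigma_W)\cdot\nabla(V-W)\le\frac C\tau\int_{B_R}|V-W|\le C\,\frac R\tau\,R^n .$$

Put $m=n+p$. The integrand on the left is nonnegative. On $B_{R/2}$ both gradients are bounded, so the strong monotonicity of $\nabla E_p$ bounds the integrand below by $c|\nabla(V-W)|^m$. Morrey's inequality gives
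$$\operatorname{osc}_{B_{R/2}}(V-W)\le CR(R/\tau)^{1/m}.$$
Apply Theorem 1.1 to $W$ in $B_{R/2}$. For $\rho\le R/4$ we obtain
$$\inf_{l\text{ affine}}\|u(\cdot,t_0)-l\|_{L^\infty(B_\rho)}\le C\Big[\tau^{1+\vartheta}+R\Big(\frac R\tau\Big)^{1/m}+\rho\Big(\frac\rho R\Big)^\alpha\Big].$$

For small $\rho$, choose
$$a=\frac\vartheta{2+2\vartheta},\qquad b=\frac a{4m},\qquad\tau=\rho^{1-a},\qquad R=\rho^{1-b}.$$
The three terms are at most $\rho^{1+\vartheta/2}$, $\rho^{1+2b}$ and $\rho^{1+\alpha b}$, respectively. By Campanato's characterization, $\nabla u(\cdot,t_0)$ is bounded in $C^{\alpha b}(B_{1/2})$, uniformly in $t_0$.

Lemma 7.1 also gives $\|u(\cdot,t)-u(\cdot,s)\|_{L^\infty(B_1)}\le C|t-s|^{1/2}$. Interpolating between $L^\infty$ and $C^{1,\alpha b}$ yields
$$\|\nabla u(\cdot,t)-\nabla u(\cdot,s)\|_{L^\infty(B_{1/2})}\le C|t-s|^{\beta/2},\qquad\beta=\frac{\alpha b}{1+\alpha b}.\qquad∎$$

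## 8. The critical exponent: proof of Theorem 1.3

Put $s=s_c\ge2$ and $p^*=np/(n-p)$. The definition of $s_c$ gives
$$\frac{s+p-2}p\,p^*=s. \tag{8.1}$$

Fix a backward cylinder $Q_R=B_R(x_0)\times(t_0-R^2,t_0]$ compactly contained in the domain. For $k>0$ define
$$Q^j=Q_{R(1+2^{-j})/2},\qquad k_j=k+1-2^{-j},\qquad Y_j=\iint_{Q^j}(u-k_j)_+^s .$$
Constants below may depend on $R$, but not on $k$ or $j$.

Let $w=(u-k_{j+1})_+$. Let $0\le\zeta\le1$ equal $1$ on $Q^{j+1}$ and vanish on the parabolic boundary of $Q^j$, with $|\nabla\zeta|^2+|\partial_t\zeta|\le C4^j$. Using Steklov averages, test the equation with $\zeta^p\min\{w,N\}^{s-2}w$. Apply Young's inequality and let $N\to\infty$. This gives
$$\sup_t\int\zeta^pw^s+\iint\zeta^pw^{s-2}|\nabla w|^p\le C4^j\iint_{Q^j}\big(w^s+w^{s+p-2}+w^{s-1}\big).$$

All three exponents on the right lie in $(0,s]$. Also $|\{w>0\}\cap Q^j|\le2^{(j+1)s}Y_j$. So the right side is at most $Cb^jY_j$, with $b=2^{s+2}$.

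Put $z=\zeta w^{(s+p-2)/p}$. By (8.1), $z^{p^*}\le\zeta^pw^s$. Therefore
$$\sup_t\int z^{p^*}+\iint|\nabla z|^p\le Cb^jY_j .$$
Sobolev's inequality on each time slice gives
$$Y_{j+1}\le\iint z^{p^*}\le C\Big(\sup_t\int z^{p^*}\Big)^{p/n}\iint|\nabla z|^p\le C\big(b^jY_j\big)^{1+p/n}.$$

Hence $Y_j\to0$, provided $Y_0$ lies below a positive threshold independent of $k$. Since $u\in L^s(Q_R)$, dominated convergence gives $Y_0\to0$ as $k\to\infty$. So $u\le k+1$ in $Q_{R/2}$ for some $k$. The same argument applies to $-u$.

Thus $u$ is locally bounded. In particular, it lies in $L^{\tilde s}_{\rm loc}$ for every $\tilde s>s_c$, and the theorem of [T4] applies. ∎

## References

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[BDGL] V. Bögelein, F. Duzaar, U. Gianazza, N. Liao, *Regularity theory for sub-critical $p$-parabolic systems with measurable coefficients*, arXiv:2601.08466.

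[C] L. Caffarelli, *A Harnack inequality approach to the regularity of free boundaries, II*, Comm. Pure Appl. Math. 42 (1989).

[CF] M. Colombo, A. Figalli, *Regularity results for very degenerate elliptic equations*, J. Math. Pures Appl. 101 (2014).

[DM] G. De Philippis, F. Maggi, *Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law*, Arch. Ration. Mech. Anal. 216 (2015).

[FFM] I. Fonseca, N. Fusco, P. Marcellini, *An existence result for a nonconvex variational problem via regularity*, ESAIM Control Optim. Calc. Var. 7 (2002).

[FS] M. Fuchs, G. Seregin, *Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids*, Lecture Notes in Math. 1749, Springer, 2000.

[GT] Y. Giga, S. Tsubouchi, *Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian*, Arch. Ration. Mech. Anal. 244 (2022).

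[IL] H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).

[K] N. Korevaar, *An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation*, Proc. Sympos. Pure Math. 45 (1986).

[LSU] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[S] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[SSA] R. Schoen, L. Simon, F. Almgren, *Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals*, Acta Math. 139 (1977).

[T1] S. Tsubouchi, *Local Lipschitz bounds for solutions to certain singular elliptic equations involving one-Laplacian*, arXiv:2007.05662.

[T2] S. Tsubouchi, *Continuous differentiability of a weak solution to very singular elliptic equations involving anisotropic diffusivity*, Adv. Calc. Var. 17 (2024).

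[T3] S. Tsubouchi, *Continuity of the spatial gradient of weak solutions to very singular parabolic equations involving the one-Laplacian*, arXiv:2306.06868.

[T4] S. Tsubouchi, *Gradient continuity for the parabolic $(1,p)$-Laplace equation under the subcritical case*, arXiv:2402.04951.

[T5] S. Tsubouchi, *Gradient continuity for the parabolic $(1,p)$-Laplace system*, arXiv:2503.16808.
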